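\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm-i}{Theorem}
\newtheorem{prop-i}[thm-i]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\gr}{\mathbf{gr}}
\newcommand{\abe}{\mathfrak a}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Mapping class groups and functions on character varieties]{Cohomology of mapping class groups with coefficients in functions on character varieties}
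\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57K20, 20J06, 14M35, 18A25}

\begin{abstract}
The mapping class group of a surface of genus $g$ acts on the algebra of regular functions on its $G$-character variety. In connection with invariant deformation quantization, Andersen and Villemoes proved that the first cohomology group of this module vanishes for $G=SL_2(\C)$. We compute the cohomology in every degree $i$, for every connected complex reductive group $G$, as soon as $g\geq 6i+3$. For a closed surface only the locally constant functions contribute. For a surface with one boundary component only the functions of the boundary holonomy contribute. The proof combines a stability theorem, whose range does not depend on $G$, with computations of Ext-groups in the category of functors on finitely generated free groups.
\end{abstract}

\maketitle

In a range of degrees which grows with the genus, the cohomology of mapping class groups is known for constant coefficients (see \cite{Harer} \cite{MW}) and for algebraic representations of the symplectic group (see \cite{Looijenga} \cite{Kawazumi}). Stability also holds for surfaces equipped with a map to a simply connected space \cite{CohenMadsen} or with a homomorphism to a finite group \cite{Putman}. Much less is known about the modules which come from character varieties. Let $\Sigma_g$ be a closed oriented surface of genus $g$, $\Mod_g$ its mapping class group and $G$ a connected complex reductive group. The group $\Mod_g$ acts on the character variety
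$$X_g(G)=\Hom(\pi_1\Sigma_g,G)/\!\!/G,$$
and therefore on its algebra of regular functions $\OO(X_g(G))$. These modules are infinite dimensional, and the stability theorems for coefficient systems of finite degree do not apply to them.

The problem of computing the cohomology of $\Mod_g$ with coefficients in functions on moduli spaces of flat connections arises in the study of invariant deformation quantizations (see \cite{Andersen}). Andersen and Villemoes proved in \cite{AV} that $H^1(\Mod_g;\OO(X_g(SL_2(\C))))=0$ for $g\geq 2$, using the basis of this algebra indexed by multicurves. They treated the abelian moduli space, again in degree one, in \cite{AV2}. To our knowledge the problem has remained open for groups of higher semisimple rank, even in degree one, and for $SL_2(\C)$ in higher degrees. We solve it in a stable range, for all groups and all degrees.

\begin{thm-i}\label{thm-closed}
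Let $G$ be a connected complex reductive group and $Z=\pi_1([G,G])$. For $g\geq 6i+3$, the inclusion of the locally constant functions induces an isomorphism
$$H^i(\Mod_g;\C)\otimes \C^{Z}\xrightarrow{\ \simeq\ } H^i\big(\Mod_g;\OO(X_g(G))\big).$$
\end{thm-i}

By the theorem of Madsen and Weiss \cite{MW}, the left-hand side is the part of degree $i$ of $\C[\kappa_1,\kappa_2,\ldots]\otimes\C^Z$, where $\kappa_j$ has degree $2j$. In particular the first cohomology group vanishes for every $G$ when $g\geq 9$. Our method gives nothing in degree one for $g\leq 8$, where the result of \cite{AV} for $SL_2(\C)$ is stronger.

Theorem \ref{thm-closed} follows from a statement for the surface $\Sigma_{g,1}$ with one boundary component, whose mapping class group we denote by $\Gamma_g$. Let $S$ be the universal cover of $[G,G]$. The boundary holonomy has a canonical lift
$$\mu_g:\Hom(\pi_1\Sigma_{g,1},G)=G^{2g}\to S,\qquad (a_1,b_1,\ldots,a_g,b_g)\mapsto [a_1,b_1]\cdots[a_g,b_g],$$
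which is invariant under $\Gamma_g$.

\begin{thm-i}\label{thm-boundary}
For every $\OO(S)$-module $M$ and $g\geq 6i+3$, the map $\mu_g$ induces an isomorphism
$$H^i(\Gamma_g;\C)\otimes M\xrightarrow{\ \simeq\ } H^i\big(\Gamma_g;\OO(G^{2g})\otimes_{\OO(S)}M\big).$$
\end{thm-i}

The module $M$ allows us to impose any algebraic condition on the boundary holonomy. The hypothesis that $G$ is reductive cannot be dropped. For the additive group, $\OO(G^{2g})$ is the symmetric algebra on $H_1(\Sigma_{g,1};\C)$, and the twisted Morita--Mumford classes give further stable classes (see \cite{Kawazumi}).

The proof of Theorem \ref{thm-boundary} takes up the first four sections. In the first one we treat degree zero, starting from the ergodicity theorem of Pickrell and Xia \cite{PX}. In the second one we deduce that the cohomology stabilizes, by adapting the argument of Ellenberg, Venkatesh and Westerland for Hurwitz spaces \cite{EVW}. In the third one we regard $A\mapsto\OO(\Hom(A,G))$ as a functor on free groups and prove vanishing results for Ext-groups with values in this functor. In the fourth one we express the stable cohomology in terms of these Ext-groups, using a theorem of Galatius and Randal-Williams \cite{GRW} on surfaces mapping to a graph. A description of this kind was obtained by Djament \cite{Djament} for automorphism groups of free groups and polynomial functors.

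The last section contains the proof of Theorem \ref{thm-closed} and of the following consequences.

\begin{prop-i}\label{prop-appl}
Let $g\geq 6i+3$.
\begin{enumerate}
\item If $\Omega$ is the $\Mod_g$-orbit of a non-empty multicurve on $\Sigma_g$, then $H^i(\Mod_g;\C[\Omega])=0$.
\item Suppose that $[G,G]$ is simply connected. Let $\mathcal A$ be a topologically free unital $\C[[\hbar]]$-algebra on which $\Mod_g$ acts by automorphisms, with an equivariant isomorphism of algebras $\mathcal A/\hbar\mathcal A\simeq\OO(X_g(G))$. Then $H^i(\Mod_g;\mathcal A)\simeq H^i(\Mod_g;\C)[[\hbar]]$.
\end{enumerate}
\end{prop-i}

\textbf{Notation}: Vector spaces and unadorned tensor products are over $\C$. We write $\OO(X)$ for the algebra of functions on an affine scheme $X$ and $\C[Y]$ for the vector space with basis a set $Y$.

We identify $\Gamma_g$ with the group of automorphisms of the free group $F_{2g}$ which fix $\zeta_g=[a_1,b_1]\cdots[a_g,b_g]$. It has a finite classifying space, so its cohomology commutes with filtered colimits of coefficients. The boundary connected sum gives inclusions $\Gamma_h\times\Gamma_r\subset\Gamma_{h+r}$. Unless stated otherwise, $\Gamma_h\subset\Gamma_g$ is supported on the first $h$ handles. A point of $G^{2g}$ consists of $g$ elements of $G^2$, which we also call handles. The handle $(1,1)$ is called trivial.

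We set
$$B=\OO(S),\qquad R_g=\OO(G^{2g}),\qquad V_g(M)=R_g\otimes_BM,$$
where $B$ acts on $R_g$ through $\mu_g$. Until the end of the proof of Theorem \ref{thm-boundary} we assume that $G=T\times S$, where $T$ is a torus.

We write $\gr$ for the category of finitely generated free groups and $\F(\gr)$ for the category of functors from $\gr$ to vector spaces. All Ext-groups are taken in $\F(\gr)$. The functors $P_n(A)=\C[A^n]$ are projective generators and $\Hom(P_n,N)=N(F_n)$. We set
$$\abe(A)=A_{ab}\otimes_\Z\C,\qquad R(A)=\OO(\Hom(A,G)).$$
Thus $R(F_{2g})=R_g$ and $R(A*A')=R(A)\otimes R(A')$.

\section{Computation of $H^0(\Gamma_g;V_g(M))$}

We show here that the invariant functions are the functions of the boundary holonomy. We need this in a form which survives the application of cohomology functors.

\begin{prop}\label{invariants}
Let $r\geq 3$. The $B$-modules $R_r$ and $R_r/B$ are flat. For every additive functor $L$ from $B$-modules to abelian groups which commutes with filtered colimits, $\mu_r$ induces an isomorphism
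$$L(B)\xrightarrow{\ \simeq\ }L(R_r)^{\Gamma_r}.$$
In particular $H^0(\Gamma_r;V_r(M))=M$.
\end{prop}

We need three lemmas. The first one is known, and we recall the usual counting argument.

\begin{lm}\label{fibres}
The map $\mu_1$ is dominant. For $g\geq2$ the map $\mu_g$ is flat and surjective, with geometrically irreducible fibres. For $g\geq 3$ these fibres are geometrically integral.
\end{lm}

\begin{proof}
We may assume that $G=S$ is simple. The map $\mu_1$ is a submersion at every pair whose centralizer is finite (see \cite{Goldman}), so it is dominant.

Let $g\geq2$ and consider $S$ as a split group scheme over $\Z$. By the formula of Frobenius, the fibre over $c\in S(\mathbb F_q)$ has
$$|S(\mathbb F_q)|^{2g-1}\sum_\chi\frac{\chi(c)}{\chi(1)^{2g-1}}$$
rational points, where $\chi$ runs over the irreducible characters of $S(\mathbb F_q)$. The sum differs from $1$ by at most $\sum_{\chi\neq1}\chi(1)^{-2}$, which tends to $0$ when $q\to\infty$ by \cite[Theorem 1.1]{LS}. Every component of a fibre has dimension at least $(2g-1)\dim S$. By the Lang--Weil estimates, the fibre over any closed point is therefore geometrically irreducible of this dimension. This property is constructible, so it holds for all fibres. The source and the target being smooth, $\mu_g$ is flat and its fibres are local complete intersections.

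For $g\geq3$ it remains to find a smooth point in each geometric fibre. We choose the first handle where $\mu_1$ is a submersion, and the other handles by the surjectivity of $\mu_{g-1}$.
\end{proof}

\begin{lm}\label{genus-two}
Every element of $R_2^{\Gamma_2}$ belongs to the field of fractions of $B$.
\end{lm}

\begin{proof}
We have $R_2=\bigoplus_\chi\chi\otimes\OO(S^4)$, where $\chi$ runs over the characters of $T^4$. The group $\Gamma_2$ permutes the summands, and every non-trivial character has an infinite orbit. So we may assume that $G=S$.

Let $U$ be a maximal compact subgroup of $S$. We use the following theorem of Pickrell and Xia \cite{PX}. For a compact oriented surface of genus at least two with boundary, the mapping class group acts ergodically, for the Lebesgue measure class, on each component of the space of conjugacy classes of representations in $U$ with prescribed conjugacy classes on the boundary.

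Let $f$ be an invariant function. Almost every $c\in U$ is a regular value of $\mu_2:U^4\to U$ and generates a dense subgroup of a maximal torus, which is then its centralizer. The boundary twist acts on the fibre $U^4_c$ by conjugation by $c^{\pm1}$. Hence the restriction of $f$ to $U^4_c$ descends to the quotient of $U^4_c$ by the centralizer of $c$. This quotient is the space which appears in the above theorem, so $f$ is locally constant on $U^4_c$.

It follows that $df\wedge\mu_2^*\omega$ vanishes at every point of $U^4$, where $\omega$ is a volume form on $S$. As $U^4$ is Zariski dense, this form vanishes on $S^4$. So $f$ is algebraic over the field of fractions of $B$. It belongs to this field because the generic fibre of $\mu_2$ is geometrically irreducible.
\end{proof}

\begin{lm}\label{fibrewise}
Let $r\geq3$, let $k$ be an algebraically closed field containing $\C$ and let $Y$ be the fibre of $\mu_r$ over a point of $S(k)$. Then $\OO(Y)^{\Gamma_r}=k$.
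\end{lm}

\begin{proof}
The scheme $Y$ is integral. For $J\subset\{1,\ldots,r\}$, let $k(J)\subset k(Y)$ be the subfield generated by the coordinates of the handles indexed by $J$. Since $\mu_1$ is dominant, the projection of $Y$ onto any $r-1$ handles is dominant. Hence
\begin{equation}\label{intersection}
k(J)\cap k(J')=k(J\cap J')\qquad\text{if } J\cup J'\neq\{1,\ldots,r\}.
\end{equation}

For $1\leq j<r$, let $J_j$ be the complement of $\{j,j+1\}$. The generic fibre of the projection of $Y$ onto the handles in $J_j$ is the spectrum of $R_2\otimes_Bk(J_j)$. Here the map $B\to k(J_j)$ is obtained by solving the equation of $Y$ for $[a_j,b_j][a_{j+1},b_{j+1}]$. It is injective because $J_j\neq\emptyset$ and $\mu_1$ is dominant. The copy of $\Gamma_2$ supported on the handles $j$ and $j+1$ acts through the factor $R_2$. By Lemma \ref{genus-two} and flat base change, its invariants form the field $k(J_j)$.

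So an invariant function $f$ belongs to all the fields $k(J_j)$. Starting from $J_1=\{3,\ldots,r\}$ and using (\ref{intersection}), we obtain by induction on $j$ that $f\in k(\{j+2,\ldots,r\})$. For $j=r-1$ this field is $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{invariants}]
Let $\phi$ be a map between flat $B$-modules which is injective after tensoring with each residue field. Then $\phi\otimes_BB/\mathfrak p$ is injective for each prime $\mathfrak p$, since a flat $B/\mathfrak p$-module embeds in its generic fibre. Every finitely generated module has a finite filtration with quotients of the form $B/\mathfrak p$. So $\phi$ is a pure monomorphism, and its cokernel is flat.

By Lemma \ref{fibres} this applies to $B\to R_r$. Let $\gamma_1,\ldots,\gamma_m$ generate $\Gamma_r$. By Lemma \ref{fibrewise} it then applies to
$$(\gamma_1-1,\ldots,\gamma_m-1):R_r/B\to R_r^{\oplus m}.$$
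A pure exact sequence is a filtered colimit of split exact sequences, so it is preserved by $L$. Therefore $0\to L(B)\to L(R_r)\to L(R_r)^{\oplus m}$ is exact.
\end{proof}

\section{Stability of $H^*(\Gamma_g;V_g(M))$}

In this section we pass from degree zero to all degrees. The strategy is the one of \cite{EVW}, with the trivial handle in the role of the central element used there.

Let $\iota_l:G^{2g-2}\to G^{2g}$ be the map which inserts a trivial handle in position $l$. As $\mu_g\iota_l=\mu_{g-1}$, it induces a map $\iota_l^*:V_g(M)\to V_{g-1}(M)$. The restriction to $\Gamma_{g-1}$ followed by $\iota_g^*$ defines the stabilization map
$$s_g:H^q(\Gamma_g;V_g(M))\to H^q(\Gamma_{g-1};V_{g-1}(M)).$$

\begin{prop}\label{stability}
For every $B$-module $M$ and $g>6q+3$, the map $s_g$ is an isomorphism in degree $q$.
\end{prop}

For $B$-modules $N$ and $M$, we denote by $N\star M$ the $B\otimes B$-module $N\otimes M$, considered as a $B$-module through the map $S\times S\to S$, $(x,y)\mapsto yx^{-1}$. Since $\mu_{h+r}$ is the product of $\mu_h$ and $\mu_r$, we have an isomorphism of $\Gamma_h\times\Gamma_r$-modules
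\begin{equation}\label{star}
V_{h+r}(M)\simeq V_h(R_r\star M).
\end{equation}
Indeed, both sides are obtained from $R_h\otimes R_r\otimes M$ by imposing the equation $\mu_h\mu_r=y$.

Let $\sigma_l\in\Gamma_g$ be the braiding of the handles $l$ and $l+1$. Up to inversion, it acts on these two handles by $(x,x')\mapsto(\mu_1(x)x'\mu_1(x)^{-1},x)$. In particular it simply exchanges them when one of them is trivial.

We recall the semi-simplicial set $W_g$ of \cite[Section 5.6]{RWW}. For $1\leq p\leq g$, its set of $(p-1)$-simplices is $\Gamma_g/\Gamma_{g-p}$. With the appropriate orientation of the braiding, the faces of such a simplex are given by right multiplication by the elements
$$\beta_{p,j}=\sigma_{g-p+j-1}\cdots\sigma_{g-p+1}\qquad(1\leq j\leq p),$$
where $\beta_{p,1}=1$. These elements centralize $\Gamma_{g-p}$. By \cite[Section 5.6]{RWW}, which rests on \cite{HV}, $W_g$ is $\lfloor(g-3)/2\rfloor$-connected.

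The augmented cochain complex of $W_g$ with values in $V_g(M)$ and Shapiro's lemma give a spectral sequence such that
\begin{equation}\label{ss}
E_1^{p,q}=H^q(\Gamma_{g-p};V_g(M)),\qquad E_\infty^{p,q}=0\ \text{ for } p+q\leq (g-1)/2.
\end{equation}
When $q$ is fixed we write $K^p_g(M)=E_1^{p,q}$. The differential $K_g^{p-1}(M)\to K_g^p(M)$ is
$$d=\sum_{j=1}^p(-1)^{j-1}\beta_{p,j}\circ\res,$$
where $\beta_{p,j}$ acts on the coefficients. The next two lemmas relate the cohomology of this complex to the stabilization maps in degree $q$.

\begin{lm}\label{homotopy}
Let $1\leq p<g$. Suppose that, for all $B$-modules, $s_{g-p}$ is injective and $s_{g-p+1}$ is surjective in degree $q$. Then $H^p(K_g(M))=0$ for all $M$.
\end{lm}

\begin{proof}
Consider the maps
$$t=\iota_g^*:K^n_g(M)\to K^{n-1}_{g-1}(M),\qquad u=\iota_{g-n}^*\circ\res:K^n_g(M)\to K^n_{g-1}(M),$$
with $t=0$ for $n=0$. By (\ref{star}), $u$ is the map $s_{g-n}$ for the module $R_n\star M$.

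For $j\leq n$ the element $\beta_{n+1,j}$ does not involve the last handle, so it commutes with $\iota_g^*$. Moving a trivial handle past the other handles does not change them, so $\iota_g^*\beta_{n+1,n+1}=\iota_{g-n}^*$. We obtain
$$td-dt=(-1)^nu\quad\text{on }K^n_g(M).$$
In particular $du=ud$. If $x\in K_g^p(M)$ is a cocycle, then $ux=\pm dtx$. By surjectivity we can write $\pm tx=uy$. Then $u(x-dy)=0$, and $x=dy$ by injectivity.
\end{proof}

\begin{lm}\label{presentation}
Let $h\geq1$. Suppose that $H^0(K_g(M))=H^1(K_g(M))=0$ for all $g>h$ and all $M$. Then $s_g$ is an isomorphism in degree $q$ for all $g>h+3$ and all $M$.
\end{lm}

\begin{proof}
Let $g=h+r$ with $r\geq3$ and let $V=V_g(M)$. For $h<l\leq g$ we apply the hypothesis to the complex $K_l(R_{g-l}\star M)$. It says that the restriction $H^q(\Gamma_l;V)\to H^q(\Gamma_{l-1};V)$ is injective, and that its image consists of the classes whose restriction to $\Gamma_{l-2}$ is fixed by $\sigma_{l-1}$.

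Let $\Gamma'_n\subset\Gamma_g$ be the subgroup supported on the last $n$ handles. We claim that the restriction identifies $H^q(\Gamma_g;V)$ with
\begin{equation}\label{image}
\{z\in H^q(\Gamma_h;V)^{\Gamma'_r}\mid \res(z)\in H^q(\Gamma_{h-1};V)^{\Gamma'_{r+1}}\}.
\end{equation}
The restriction is injective, and it takes its values in this set because inner automorphisms act trivially on cohomology. Conversely, let $z=z_h$ be in this set. As $\sigma_h\in\Gamma'_{r+1}$, it extends to a class $z_{h+1}$ on $\Gamma_{h+1}$. Suppose that it extends to classes $z_{h+1},\ldots,z_l$ with $h<l<g$. The element $\sigma_l\in\Gamma'_r$ fixes $z_h$, hence it fixes $z_{l-1}$ by injectivity. So $z_l$ extends to $\Gamma_{l+1}$. This proves the claim.

We now show that (\ref{image}) does not depend on $r$. Consider the functors
$$L_l(N)=H^q(\Gamma_l;V_l(N\star M)),\qquad L'(N)=H^q(\Gamma_{h-1};V_h(N\star M)),$$
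to which Proposition \ref{invariants} applies. By (\ref{star}) we have
$$H^q(\Gamma_h;V)=L_h(R_r),\qquad H^q(\Gamma_{h-1};V)=L'(R_r)=L_{h-1}(R_{r+1}).$$
So the two groups of invariants in (\ref{image}) are $L_h(B)$ and $L_{h-1}(B)$. The map $\mu_{r+1}$ factors as $G^2\times G^{2r}\to G^2\times S\to S$. Hence the inclusion of $L_{h-1}(B)$ factors as
$$L_{h-1}(B)\xrightarrow{\ \nu\ }L'(B)\to L'(R_r),$$
where $\nu$ does not depend on $r$ and the second map is injective. Thus
$$H^q(\Gamma_{h+r};V_{h+r}(M))\simeq\{z\in L_h(B)\mid \res(z)\in\mathrm{Im}(\nu)\}$$
for all $r\geq3$. These isomorphisms are compatible with stabilization since $\mu_{r+1}\iota_{r+1}=\mu_r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stability}]
We argue by induction on $q$, for all modules at once. The case $q=0$ is Proposition \ref{invariants}. Let $q\geq1$ and $g\geq 6q+1$. By the inductive hypothesis and Lemma \ref{homotopy}, the spectral sequence (\ref{ss}) satisfies
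$$E_2^{p,q'}=0\qquad\text{for } q'<q \text{ and } 1\leq p\leq g-6q'-4.$$
For $n\geq2$, the differentials $d_n$ leaving the positions $(0,q)$ and $(1,q)$ land in the positions $(n,q-n+1)$ and $(n+1,q-n+1)$. These groups are zero, since $g-6(q-n+1)-4\geq 6n-9\geq n+1$. No such differential enters the positions $(0,q)$ or $(1,q)$, and $q+1\leq(g-1)/2$. Hence $E_2^{0,q}=E_2^{1,q}=0$. We conclude by Lemma \ref{presentation} with $h=6q$.
\end{proof}

\section{Vanishing of Ext-groups in $\F(\gr)$}

We use two tools here: the bar resolution of the abelianization functor \cite[Proposition 5.1]{JP} and the sum-diagonal adjunction. They were combined in \cite{Vespa} to compute the Ext-groups between tensor powers of the abelianization.

Some of our functors are not known to have resolutions by finitely generated projectives, so we enlarge the class of coefficients. Throughout this section $\Phi$ denotes a $\C$-linear functor from vector spaces to vector spaces. Such a functor is exact, but it need not preserve infinite direct sums.

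\begin{defi}
A functor $N\in\F(\gr)$ is negligible if $\Ext^*(N,\Phi\circ R)=0$ for all $\Phi$. A morphism of functors, or of non-negatively graded chain complexes of functors, is an equivalence if it induces an isomorphism on $\Ext^*(-,\Phi\circ R)$ for all $\Phi$.
\end{defi}

By the hypercohomology spectral sequence, a chain map which induces an equivalence on each homology functor is an equivalence.

For $A\in\gr$, let $\Sub(A)$ be the set of finitely generated subgroups of $A$. These subgroups are free. For $Q\in\F(\gr)$ we set
$$Q^\sharp(A)=\bigoplus_{H\in\Sub(A)}Q(H).$$
A homomorphism $\phi:A\to A'$ acts through the maps $Q(H)\to Q(\phi(H))$. The inclusions $H\subset A$ define a morphism $Q^\sharp\to Q$.

\begin{prop}\label{vanishing}
Let $Q\in\F(\gr)$.
\begin{enumerate}
\item The functor $Q\otimes\abe$ is negligible.
\item The morphism $Q^\sharp\to Q$ is an equivalence.
\end{enumerate}
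\end{prop}

Both parts use the following substitute for the K\"unneth formula.

\begin{lm}\label{kunneth}
For $N,N'\in\F(\gr)$ there is a first quadrant spectral sequence
$$E_2^{i,j}=\Ext^i(N,\Psi^j\circ R)\Longrightarrow\Ext^{i+j}(N\otimes N',\Phi\circ R),$$
where $\Psi^j(W)=\Ext^j(N',\Phi(W\otimes R))$. In particular, if $N'$ is negligible then so is $N\otimes N'$.
\end{lm}

\begin{proof}
Let $P_\bullet$ and $P'_\bullet$ be resolutions of $N$ and $N'$ by direct sums of functors $P_n$. Since $P_n\otimes P_m=P_{n+m}$, the complex $P_\bullet\otimes P'_\bullet$ is a projective resolution of $N\otimes N'$. The sum-diagonal adjunction and the equality $R(A*A')=R(A)\otimes R(A')$ give an isomorphism of double complexes
\begin{equation}\label{sum-diagonal}
\Hom(P_\bullet\otimes P'_\bullet,\Phi\circ R)\simeq\Hom\Big(P_\bullet,\ A\mapsto\Hom\big(P'_\bullet,\Phi(R(A)\otimes R)\big)\Big).
\end{equation}
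We take the cohomology with respect to $P'_\bullet$ first.
\end{proof}

The join of subgroups makes $\Lambda=\C[\Sub]$ a functor to augmented commutative algebras. Let $I$ be its augmentation ideal. The proof of the next lemma is the argument by which Beilinson and Drinfeld prove the contractibility of the Ran space \cite[3.4.1]{BD}.

\begin{lm}\label{ran}
The functor $I$ is negligible.
\end{lm}

\begin{proof}
We have $\Lambda=\C\oplus I$. A morphism $f:\Lambda\to\Phi\circ R$ is determined by its values $f_n\in\Phi(\OO(G^n))$ on the elements $[F_n]\in\Lambda(F_n)$. The element $f_n$ is invariant under $\Aut(F_n)$.

For $n\geq3$, a function on $G^n$ which is invariant under $\Aut(F_n)$ is constant. Indeed, it does not change when the last variable is multiplied by a word in the first two, and the pairs generating a Zariski dense subgroup of $G$ are Zariski dense in $G^2$. So the function does not depend on the last variable, nor by symmetry on any other. As $\Aut(F_n)$ is finitely generated and $\Phi$ is exact, we obtain $f_n\in\Phi(\C)$ for $n\geq3$. The surjections $F_{n+1}\to F_n$ show that all the $f_n$ are equal. Hence $f$ vanishes on $I$, and $\Hom(I,\Phi\circ R)=0$.

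The elements $x_H=[H]-1$, for $H$ non-trivial, form a basis of $I(A)$. The relation $[H]^2=[H]$ gives $x_H^2=-x_H$. So the natural map $x_H\mapsto-x_H\otimes x_H$ is a section of the product $I\otimes I\to I$.

Suppose that $\Ext^j(I,\Phi\circ R)=0$ for all $j<i$ and all $\Phi$, where $i\geq1$. By Lemma \ref{kunneth} the groups $\Ext^j(I\otimes I,\Phi\circ R)$ vanish for $j<2i$. The same is then true for the direct summand $I$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
(1) A free group has no homology in degrees greater than one, so the bar complex gives a projective resolution $\cdots\to P_3\to P_2\to P_1$ of $\abe$. Therefore $\Ext^*(\abe,\Phi\circ R)$ is the cohomology of the complex obtained by applying $\Phi$ to
$$0\to\OO(G)\to\OO(G^2)\to\OO(G^3)\to\cdots.$$
This complex computes the rational cohomology groups $H^n(G,\C)$ for $n\geq1$, which are zero because $G$ is reductive. So $\abe$ is negligible, and we apply Lemma \ref{kunneth}.

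(2) The functor $Q^\sharp$ is a module over $\Lambda$, the element $[H']$ acting through the maps $Q(H)\to Q(\langle H,H'\rangle)$. Fix $A$. The element $e=[A]$ is an idempotent of $\Lambda(A)$ and $[H]e=e$ for all $H$. So the trivial module $\C\simeq\Lambda(A)e$ is projective, and $\C\otimes_{\Lambda(A)}Q^\sharp(A)\simeq Q(A)$. The normalized bar construction thus gives an exact sequence, natural in $A$:
$$\cdots\to I^{\otimes2}\otimes Q^\sharp\to I\otimes Q^\sharp\to Q^\sharp\to Q\to0.$$
The functors $I^{\otimes n}\otimes Q^\sharp$ are negligible for $n\geq1$ by Lemmas \ref{kunneth} and \ref{ran}.
\end{proof}

\section{Computation of the stable cohomology}

We now identify the stable groups provided by Proposition \ref{stability}. Let $\Gamma_\infty$ be the union of the groups $\Gamma_g$.

\begin{thm}\label{stable}
The maps $\mu_g$ induce an isomorphism
$$H^i(\Gamma_\infty;\C)\otimes B\xrightarrow{\ \simeq\ }\lim_gH^i(\Gamma_g;R_g).$$
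\end{thm}

The topological ingredient is the following result. For $H\in\gr$ and $w\in[H,H]$, let $E_g(H,w)$ be the set of surjective homomorphisms $F_{2g}\to H$ which send $\zeta_g$ to $w$. Adding a trivial handle maps $E_g(H,w)$ to $E_{g+1}(H,w)$.

\begin{thm}[Galatius and Randal-Williams]\label{GRW}
The Pontryagin--Thom construction induces an isomorphism
$$\colim_gH_*(\Gamma_g;\C[E_g(H,w)])\simeq H_*\big(\Omega_0^\infty(MTSO(2)\wedge BH_+);\C\big),$$
which is natural with respect to surjections $(H,w)\to(H',w')$.
\end{thm}

\begin{rem}
This is \cite[Theorem 1.5]{GRW} in dimension $2n=2$, for the tangential structure $\theta:BSO(2)\times BH\to BO(2)$. That theorem concerns the moduli space of $\theta$-manifolds with prescribed boundary and $n$-connected structure map. If this space is not empty, then after stabilization by infinitely many copies of $S^n\times S^n$ it has the homology of $\Omega^\infty MT\theta$. In our case the boundary is a loop representing $w$, and the moduli space is the disjoint union of the homotopy quotients of the sets $E_g(H,w)$ by the groups $\Gamma_g$. Since $BH$ is a wedge of circles and $\pi_{-1}MTSO(2)=0$, we have $\pi_0MT\theta\simeq\Z$, detected by the genus. The translation to the component of zero is well defined up to homotopy, so the isomorphism is natural.
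\end{rem}

We denote by $D$ the functor $A\mapsto[A,A]$ from $\gr$ to groups.

\begin{lm}\label{decomposition}
For every vector space $W$ there is an isomorphism, natural in $W$:
$$\bigoplus_{q+j=i}H^q(\Gamma_\infty;\C)\otimes\Ext^j(\C[D],W\otimes R)\xrightarrow{\ \simeq\ }\lim_gH^i(\Gamma_g;W\otimes R_g).$$
\end{lm}

\begin{proof}
Let $\K_g(A)$ be the bar complex of $\Gamma_g$ with coefficients in $P_{2g}(A)=\C[\Hom(F_{2g},A)]$. This is a complex of projective functors, and the Yoneda lemma gives
$$\Ext^i(\K_g,W\otimes R)=H^i(\Gamma_g;W\otimes R_g).$$
Adding a trivial handle defines maps $\K_{g-1}\to\K_g$ which induce the maps $s_g$. Let $\K$ be their colimit. By Proposition \ref{stability} for $M=B\otimes W$, there is no $\lim^1$ term in the Milnor sequence. So the right-hand side of the statement is $\Ext^i(\K,W\otimes R)$.

The image $H$ of a homomorphism $F_{2g}\to A$ and its value $w$ on $\zeta_g$ are preserved by $\Gamma_g$ and by stabilization. Decomposing $\K(A)$ according to $(H,w)$ and applying Theorem \ref{GRW}, we obtain $H_q(\K)\simeq Q_q^\sharp$, where
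$$Q_q(A)=\C[D(A)]\otimes H_q\big(\Omega_0^\infty(MTSO(2)\wedge BA_+);\C\big).$$
With complex coefficients, the homology of a connected infinite loop space is the free graded commutative algebra on its homotopy groups. Moreover
$$\pi_n(MTSO(2)\wedge BA_+)\otimes_\Z\C\simeq\big(\pi_nMTSO(2)\otimes_\Z\C\big)\oplus\big(\pi_{n-1}MTSO(2)\otimes_\Z\abe(A)\big)$$
naturally in $A$. So the map $BA\to *$ induces a surjection
$$Q_q\to\C[D]\otimes H_q(\Gamma_\infty;\C)$$
whose kernel is a direct summand of a finite sum of functors $\C[D]\otimes\abe^{\otimes n}$ with $n\geq1$. By Proposition \ref{vanishing}, this surjection and the map $Q_q^\sharp\to Q_q$ are equivalences.

Evaluation at $\zeta_g$ defines a chain map $\K\to\C[D]\otimes C_*(\Gamma_\infty;\C)$. By the naturality in Theorem \ref{GRW} for the surjections $H\to1$, it induces in homology the composite of these two equivalences. Hence it is an equivalence. The complex $C_*(\Gamma_\infty;\C)$ is homotopy equivalent to its homology, which is finite dimensional in each degree, and the lemma follows.
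\end{proof}

It remains to compute $\Ext^*(\C[D],R)$. For a functor $Y$ from $\gr$ to sets we write
$$\mathcal H^*(Y)=\Ext^*(\C[Y],R).$$
We say that $Y$ is \emph{finitary} if the map $W\otimes\mathcal H^*(Y)\to\Ext^*(\C[Y],W\otimes R)$ is bijective for every vector space $W$. By (\ref{sum-diagonal}), if $Y$ and $Y'$ are finitary then so is $Y\times Y'$, and the external product
$$\mathcal H^*(Y)\otimes\mathcal H^*(Y')\to\mathcal H^*(Y\times Y')$$
is an isomorphism. In particular, if $E$ is a finitary functor to groups then $\mathcal H^*(E)$ is a graded commutative Hopf algebra.

Suppose that $E$ acts on the right on a finitary functor $Y$. The bar construction $\C[Y\times E^\bullet]$ gives a first quadrant spectral sequence
\begin{equation}\label{cobar}
E_1^{n,*}=\mathcal H^*(Y)\otimes\mathcal H^*(E)^{\otimes n}\Longrightarrow\Ext^*(\C[Y\times E^\bullet],R),
\end{equation}
whose first differential is the cobar differential.

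\begin{lm}\label{hopf}
In this situation, suppose that $\mathcal H^0(E)=\OO(J)$ for a reductive group $J$, and that $\mathcal H^*(Y)$ and $\Ext^*(\C[Y\times E^\bullet],R)$ are concentrated in degree zero. Suppose moreover that one of the following conditions holds:
\begin{enumerate}
\item $E$ is commutative and $Y$ is a point;
\item the $J$-module $\mathcal H^0(Y)$ contains the regular representation $\OO(J)$.
\end{enumerate}
Then $\mathcal H^i(E)=0$ for all $i>0$.
\end{lm}

\begin{proof}
Otherwise, let $i>0$ be minimal such that $\mathcal H^i(E)\neq0$. The coproduct makes $\mathcal H^i(E)$ an $\OO(J)$-bicomodule. Let $N$ be the subspace of invariants for the right coaction; it is a left comodule. With the right coaction and the product, $\mathcal H^i(E)$ is a Hopf module over $\OO(J)$. By the fundamental theorem on Hopf modules, $\mathcal H^i(E)\simeq N\otimes\OO(J)$, so $N\neq0$.

In the spectral sequence (\ref{cobar}), the rows strictly between $0$ and $i$ are zero. We have $E_2^{n,0}=H^n(J,\mathcal H^0(Y))=0$ for $n>0$, since $J$ is reductive. So $E_2^{1,i}$ survives, and it is zero by the hypothesis on the abutment.

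On the other hand $E_1^{0,i}=0$, and the differential on $E_1^{1,i}$ is
$$y\otimes x\mapsto\rho(y)\otimes x-y\otimes\Delta(x)+y\otimes x\otimes1,$$
where $\rho$ is the coaction on $\mathcal H^0(Y)$. Its kernel $E_2^{1,i}$ is the cotensor product $\mathcal H^0(Y)\,\square_{\OO(J)}\,N$. In case (1) the left and right coactions coincide, so this group is $N$. In case (2) it contains $\OO(J)\,\square_{\OO(J)}\,N=N$. In both cases we obtain a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Let $Id$ be the functor $A\mapsto A$. Since $\C[Id]=P_1$, it is finitary and $\mathcal H^*(Id)=\OO(G)$ is concentrated in degree zero.

We first show that $\mathcal H^0(D)=B$. Every element of $D(A)$ is the image of $\zeta_g$ under a homomorphism $F_{2g}\to A$ for all large $g$. So a morphism $\C[D]\to R$ is determined by its values $f_g\in R_g$ on the elements $\zeta_g$, for $g\geq3$. These values are $\Gamma_g$-invariant, so they belong to $B$ by Proposition \ref{invariants}, and they are all equal by naturality. Conversely, the restriction $\OO(G)=\mathcal H^0(Id)\to\mathcal H^0(D)\subset B$ is the restriction of functions from $G$ to $S$, which is surjective. Hence $\mathcal H^0(D)=\OO(S)$ as a Hopf algebra.

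By Proposition \ref{stability}, the limit in Lemma \ref{decomposition} is reached at a genus which does not depend on $W$. So this limit commutes with direct sums in $W$. The same holds for its direct summand $\Ext^i(\C[D],W\otimes R)$. Thus $D$ is finitary.

Let $E(A)=A_{ab}$. The group $D(A)$ acts freely on $A$ with quotient $E(A)$, so $\C[Id\times D^\bullet]$ is a resolution of $\C[E]$. All the functors $Id\times D^n$ are finitary, hence so is $E$, and $\mathcal H^0(E)=\OO(G)^S=\OO(T)$.

The homology functors of the bar construction $\C[E^\bullet]$ are the exterior powers of $\abe$. They are negligible in positive degrees by Proposition \ref{vanishing}. So $\Ext^*(\C[E^\bullet],R)=\C$, and the first case of Lemma \ref{hopf} shows that $\mathcal H^*(E)$ is concentrated in degree zero.

We can now apply the second case of Lemma \ref{hopf} to the action of $D$ on $Id$. It gives $\mathcal H^j(D)=0$ for $j>0$. In Lemma \ref{decomposition} for $W=\C$ only the summand $H^i(\Gamma_\infty;\C)\otimes B$ remains, and on this summand the map is the one induced by the maps $\mu_g$.
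\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-boundary}]
We first keep the assumption $G=T\times S$. The map of the statement is compatible with stabilization. Its target does not depend on $g\geq6i+3$ by Proposition \ref{stability}. The same holds for its source, by the same proposition for the trivial group. So it is enough to prove that this map is an isomorphism for $g$ large.

By Theorem \ref{stable} and Proposition \ref{stability}, for $g$ large we have $H^j(\Gamma_g;R_g/B)=0$ for all $j\leq i+\dim S$. A flat $B$-module $N$ is a filtered colimit of finitely generated free modules, so the same vanishing holds for $(R_g/B)\otimes_BN$. The module $M$ has a flat resolution of length at most $\dim S$, and $R_g/B$ is flat. We deduce that $H^j(\Gamma_g;(R_g/B)\otimes_BM)=0$ for $j\leq i$. The exact sequence
$$0\to M\to V_g(M)\to(R_g/B)\otimes_BM\to0$$
gives the result.

For an arbitrary connected reductive group $G$, there is an isogeny $\tilde G=T\times S\to G$ with finite central kernel $C$. The group $\Hom(F_{2g},C)$ acts on $\tilde G^{2g}$ by multiplication, with quotient $G^{2g}$. It preserves $\mu_g$ and it is normalized by $\Gamma_g$. Averaging over this group gives a $B$-linear and $\Gamma_g$-equivariant retraction $\OO(\tilde G^{2g})\to\OO(G^{2g})$. So the isomorphism for $\tilde G$ is the composite of the map for $G$ and of an injection. Hence the map for $G$ is an isomorphism.
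\end{proof}

\section{Applications}

From now on $G$ is any connected reductive group. We pass to character varieties by taking invariants under conjugation, beginning with the surface $\Sigma_{g,1}$.

\begin{prop}\label{relative}
Let $C\subset S$ be a closed subscheme which is stable under conjugation. For $g\geq6i+3$ we have an isomorphism
$$H^i(\Gamma_g;\C)\otimes\OO(C)^G\xrightarrow{\ \simeq\ }H^i\big(\Gamma_g;\OO(\mu_g^{-1}(C))^G\big).$$
\end{prop}

\begin{proof}
We apply Theorem \ref{thm-boundary} to $M=\OO(C)$. The Reynolds operator of $G$ commutes with $\mu_g^*$ and with the action of $\Gamma_g$. So the map of the statement is a direct summand of an isomorphism.
\end{proof}

For $C=S$ this computes the cohomology with coefficients in the functions on the whole character variety of $\Sigma_{g,1}$. If $C$ is the closure of a conjugacy class, we obtain $H^i(\Gamma_g;\C)$.

\begin{proof}[Proof of Theorem \ref{thm-closed}]
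We identify $Z$ with the kernel of $S\to G$. Then $\Hom(\pi_1\Sigma_g,G)=\mu_g^{-1}(Z)$. By Lemma \ref{fibres} for $\tilde G$, this scheme is reduced and its connected components are the fibres over the points of $Z$. So $\C^Z=\OO(Z)$ is the algebra of locally constant functions on $X_g(G)$. By Proposition \ref{relative}, the inclusion $\C^Z\to\OO(X_g(G))$ induces an isomorphism on $H^j(\Gamma_g;-)$ for all $j\leq i$.

Let $\Mod_g^1$ be the mapping class group of $\Sigma_g$ with a marked point. The group $\Gamma_g$ is a central extension of $\Mod_g^1$ by $\Z$, with Euler class $e$. For a $\C[\Mod_g]$-module $V$ we have the Gysin sequence
$$H^{j-1}(\Gamma_g;V)\to H^{j-2}(\Mod^1_g;V)\to H^j(\Mod^1_g;V)\to H^j(\Gamma_g;V)\to H^{j-1}(\Mod_g^1;V).$$
By induction on $j$ and the five lemma, the inclusion induces an isomorphism on $H^j(\Mod_g^1;-)$ for $j\leq i$.

Finally, the projection $p:\Mod_g^1\to\Mod_g$ has kernel $\pi_1\Sigma_g$, and integration along the fibre satisfies $p_!(e\cdot p^*x)=\pm(2g-2)x$. So $H^i(\Mod_g;V)$ is a direct summand of $H^i(\Mod_g^1;V)$, naturally in $V$. The theorem follows.
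\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-appl}]
Suppose that $[G,G]$ is simply connected. Evaluation at the trivial representation splits the inclusion of the constants in $\OO(X_g(G))$. So Theorem \ref{thm-closed} gives
\begin{equation}\label{reduced}
H^j\big(\Mod_g;\OO(X_g(G))/\C\big)=0\qquad\text{for } j\leq i.
\end{equation}

(1) The trace functions of the multicurves form a basis of $\OO(X_g(SL_2(\C)))$ (see \cite{CM}), the empty multicurve giving the constant function $1$. So $\C[\Omega]$ is a direct summand of $\OO(X_g(SL_2(\C)))/\C$, and we apply (\ref{reduced}).

(2) Let $N$ be the quotient of $\mathcal A$ by $\C[[\hbar]]\cdot1$. It is the limit of the modules $N/\hbar^nN$, each of which is an iterated extension of copies of $\OO(X_g(G))/\C$. By (\ref{reduced}) and the Milnor sequence, $H^j(\Mod_g;N)=0$ for $j\leq i$. Hence the unit induces an isomorphism from $H^i(\Mod_g;\C)[[\hbar]]$ to $H^i(\Mod_g;\mathcal A)$.
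\end{proof}

\begin{thebibliography}{99}

\bibitem{Andersen} J. E. Andersen, \emph{Hitchin's connection, Toeplitz operators, and symmetry invariant deformation quantization}, Quantum Topol. \textbf{3} (2012).

\bibitem{AV} J. E. Andersen and R. Villemoes, \emph{The first cohomology of the mapping class group with coefficients in algebraic functions on the $SL_2(\C)$ moduli space}, Algebr. Geom. Topol. \textbf{9} (2009).

\bibitem{AV2} J. E. Andersen and R. Villemoes, \emph{Cohomology of mapping class groups and the abelian moduli space}, Quantum Topol. \textbf{3} (2012).

\bibitem{BD} A. Beilinson and V. Drinfeld, \emph{Chiral algebras}, Amer. Math. Soc. Colloq. Publ., vol. 51, 2004.

\bibitem{CM} L. Charles and J. March\'e, \emph{Multicurves and regular functions on the representation variety of a surface in $SU(2)$}, Comment. Math. Helv. \textbf{87} (2012).

\bibitem{CohenMadsen} R. L. Cohen and I. Madsen, \emph{Surfaces in a background space and the homology of mapping class groups}, Proc. Sympos. Pure Math., vol. 80, Part 1, 2009.

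\bibitem{Djament} A. Djament, \emph{D\'ecomposition de Hodge pour l'homologie stable des groupes d'automorphismes des groupes libres}, Compos. Math. \textbf{155} (2019).

\bibitem{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. (2) \textbf{183} (2016).

\bibitem{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. (2) \textbf{186} (2017).

\bibitem{Goldman} W. M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984).

\bibitem{Harer} J. L. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. (2) \textbf{121} (1985).

\bibitem{HV} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. \textbf{17} (2017).

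\bibitem{JP} M. Jibladze and T. Pirashvili, \emph{Cohomology of algebraic theories}, J. Algebra \textbf{137} (1991).

\bibitem{Kawazumi} N. Kawazumi, \emph{On the stable cohomology algebra of extended mapping class groups for surfaces}, Groups of diffeomorphisms, Adv. Stud. Pure Math., vol. 52, 2008.

\bibitem{LS} M. W. Liebeck and A. Shalev, \emph{Character degrees and random walks in finite groups of Lie type}, Proc. London Math. Soc. (3) \textbf{90} (2005).

\bibitem{Looijenga} E. Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. \textbf{5} (1996).

\bibitem{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. (2) \textbf{165} (2007).

\bibitem{PX} D. Pickrell and E. Z. Xia, \emph{Ergodicity of mapping class group actions on representation varieties, II. Surfaces with boundary}, Transform. Groups \textbf{8} (2003).

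\bibitem{Putman} A. Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. \textbf{23} (2023).

\bibitem{RWW} O. Randal-Williams and N. Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. \textbf{318} (2017).

\bibitem{Vespa} C. Vespa, \emph{Extensions between functors from free groups}, Bull. Lond. Math. Soc. \textbf{50} (2018).

\end{thebibliography}

\end{document}
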